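\documentclass[11pt]{article}

\usepackage{amsmath, amsfonts, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{Ergodic properties of boundary-driven Bose--Hubbard lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Bose--Hubbard model on a finite chain or box, coupled at the boundary to
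Lindblad particle reservoirs of arbitrary densities, has a unique steady state, which
attracts every initial state. There is no cutoff on the number of particles and no smallness
assumption. The convergence is stretched exponential with the optimal exponent $1/(2\ell)$,
where $\ell$ is the largest distance of a site from the reservoirs. The proof applies the
Foster--Lyapunov method to the quantum jump process, and rests on an asymptotic formula for
the generator at large occupation numbers.
\end{abstract}

\section{Introduction}

Let $\Lambda$ be the vertex set of a connected graph with $L < \infty$ vertices, and let
$\cH = \ell^2(\N_0^\Lambda)$ be the bosonic Fock space, with the occupation basis
$|m\rangle$, $m \in \N_0^\Lambda$. We write $a_j$, $a_j^*$ and $n_j = a_j^* a_j$ for the
annihilation, creation and number operators at the site $j$, and put
$n = (n_j)_{j \in \Lambda}$, $\cN = \sum_j n_j$. The eigenspace $\cH_k = \ker(\cN - k)$ is
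finite dimensional. The Bose--Hubbard Hamiltonian is
\[
H = \frac{U}{2} \sum_{j} n_j (n_j - 1) + \sum_{i,j} h_{ij} a_i^* a_j ,
\]
where $U \in \R \setminus \{0\}$, and $h$ is a Hermitian matrix whose off-diagonal entry
$h_{ij}$ is nonzero exactly when $i$ and $j$ are neighbors. Each site $b$ of a nonempty set
$B \subset \Lambda$ is coupled to a reservoir with loss and gain rates
\begin{equation} \label{eq:rates}
\gamma_b^- > \gamma_b^+ \geq 0 .
\end{equation}
These inequalities say that the density $\gamma_b^+/(\gamma_b^- - \gamma_b^+)$ of the
reservoir is finite. A state, that is a positive operator $\varrho$ of trace one, evolves by
the Lindblad equation
\begin{equation} \label{eq:lindblad}
\frac{\d \varrho}{\d t} = G \varrho + \varrho G^* + \sum_{J} J \varrho J^*, \qquad
G = - \i H - \frac12 \sum_J J^* J ,
\end{equation}
where $J$ runs through the jump operators $(\gamma_b^-)^{1/2} a_b$ and
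$(\gamma_b^+)^{1/2} a_b^*$, $b \in B$. The generator acting on observables is
\begin{equation} \label{eq:gen}
\cL X = \i [H, X] + \sum_{b \in B}
\left( \gamma_b^- \cD_{a_b} + \gamma_b^+ \cD_{a_b^*} \right) X, \qquad
\cD_z X = \tfrac12 \left( z^* [X, z] + [z^*, X] z \right).
\end{equation}
We denote the solution of (\ref{eq:lindblad}) by $\cT_t \varrho$; its construction is
recalled in Section \ref{sect:FL}. A state fixed by every $\cT_t$ is called steady.

\medskip

Equation (\ref{eq:lindblad}) is a standard model for the transport of interacting bosons; see
Ivanov, Kordas, Komnik and Wimberger \cite{IKKW}, Bychek, Muraev, Maksimov and Kolovsky
\cite{BMMK}, and the review by Landi, Poletti and Schaller \cite{LPS}. Its steady state is
usually computed after a truncation of the Fock space, or in a semiclassical approximation.
That the untruncated equation has a steady state is clear in three cases. For $U = 0$ the
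model is solvable, see Prosen and Seligman \cite{PS}. If all the ratios
$\gamma_b^+/\gamma_b^-$ are equal to $x$, then a multiple of $x^{\cN}$ is steady. If
$B = \Lambda$, then
\[
\cL \cN = \sum_{b \in B} \left( \gamma_b^+ - (\gamma_b^- - \gamma_b^+) n_b \right)
\]
shows that $\cN$ is a Lyapunov operator, as required by the general criteria of Fagnola and
Rebolledo \cite{FR}. This argument fails once a site has no reservoir. We know of no earlier
existence proof even for the interacting chain of three sites between unequal reservoirs.

The obstacle is that a highly occupied site oscillates much faster than its neighbors and
almost decouples from them. The same obstacle is known for classical oscillators between heat
baths. When the coupling is at least as strong as the pinning, Cuneo, Eckmann, Hairer and
Rey-Bellet \cite{CEHR} prove existence and exponential convergence for general networks. In
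the opposite case, which corresponds to our model, Hairer and Mattingly \cite{HM} prove
existence for three oscillators. Chains of three and four rotors are treated by Cuneo, Eckmann
and Poquet \cite{CEP} and by Cuneo and Eckmann \cite{CE}. Slow dissipation in deterministic
damped chains is studied in \cite{CEW, DLS, EW}.

We settle existence, uniqueness and the speed of convergence for (\ref{eq:lindblad}) on chains
and boxes of any size. We use the Foster--Lyapunov method, as in Kevei's work \cite{K} on generalized
Ornstein--Uhlenbeck processes. There the explicit generator is shown to reduce at infinity to
the contribution of the multiplicative noise alone. The sign of this contribution gives a drift
condition, and the theorems of Douc, Fort and Guillin \cite{DFG} turn it into subexponential
rates. Here, on suitable test operators, $\cL$ reduces at infinity to the contribution of
the highly occupied sites nearest to the reservoirs, and the sign is given by
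(\ref{eq:rates}).

The reduction needs more work than in \cite{K}, because it depends on the direction in which
$n$ tends to infinity. It uses resonant normal forms and the geometry of resonances, which go
back to Nekhoroshev \cite{N}. They were applied to lattices by De Roeck and Huveneers
\cite{DRH}, and to the closed Bose--Hubbard model by Bols and De Roeck \cite{BDR}. The idea of
assembling a global function from affine pieces whose slopes fit the position appears, for
reaction networks, in \cite{OAI}. What we add is the computation of the dissipation in an
arbitrary resonant zone, and a way to combine the zones which needs no information on the
slow motion inside them.

\smallskip

Section \ref{sect:main} states the results. Theorem \ref{thm:erg} gives ergodicity, Theorem
\ref{thm:rate} the rate, and Theorem \ref{thm:opt} its optimality. In Section \ref{sect:FL} we
pass to a classical Markov process, and state the drift condition (Proposition
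\ref{prop:drift}) and the petiteness of compact sets (Proposition \ref{prop:petite}). Section
\ref{sect:proofs} has the proofs. Its main step is the asymptotic formula of Proposition
\ref{prop:local}.

\section{Main results and discussion} \label{sect:main}

\subsection{Results}

Let $\dist$ be the graph distance, and $\| \cdot \|_1$ the trace norm. We assume throughout
that $B \neq \Lambda$, so that the depth
\[
\ell = \max_{j \in \Lambda} \dist(j, B)
\]
is at least one. Besides $U \neq 0$ and (\ref{eq:rates}), our only standing assumption is
geometric:
\begin{equation} \label{eq:path}
\begin{gathered}
\text{for every nonempty } F \subset \Lambda \text{ there is a } b \in B
\text{ from which} \\
\text{exactly one path of length } \dist(B,F) \text{ leads to } F.
\end{gathered}
\end{equation}
Paths of length zero are allowed. Chains and boxes satisfy (\ref{eq:path}), see Subsection
\ref{subsect:special}.

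\begin{theorem} \label{thm:erg}
There is a unique steady state $\varrho_\infty$, and for every state $\varrho$
\[
\lim_{t \to \infty} \| \cT_t \varrho - \varrho_\infty \|_1 = 0 .
\]
Moreover, $\varrho_\infty$ commutes with $\cN$, and
$\Tr ( \varrho_\infty e^{\cN^\beta} ) < \infty$ for every $\beta \in (0,1)$.
\end{theorem}

In particular, all polynomials in the $a_j$, $a_j^*$, such as densities and currents, have
finite stationary expectations. The rate of convergence depends only on the depth.

\begin{theorem} \label{thm:rate}
For every $\kappa \in (0, 1/(2\ell))$ there are $\beta < 1$ and $C > 0$ such that for every
state $\varrho$ and every $t \geq 0$
\[
\| \cT_t \varrho - \varrho_\infty \|_1 \leq C \Tr ( \varrho \, e^{\cN^\beta} ) \, e^{-t^\kappa}.
\]
\end{theorem}

Let $t_{\mathrm{mix}}(N)$ be the infimum of the times $t$ at which
$\| \cT_t \varrho - \varrho_\infty \|_1 \leq 1/2$ for all states $\varrho$ supported on
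$\cH_0 \oplus \dots \oplus \cH_N$.

\begin{theorem} \label{thm:opt}
As $N \to \infty$,
\[
t_{\mathrm{mix}}(N) = N^{2 \ell + o(1)} .
\]
Consequently, no bound of the form
$\| \cT_t \varrho - \varrho_\infty \|_1 \leq C \Tr (\varrho \, e^{C \cN}) e^{- c t^\kappa}$
with $c > 0$ and $\kappa > 1/(2\ell)$ holds for all $\varrho$. In particular, this excludes
exponential convergence.
\end{theorem}

Informally, Proposition \ref{prop:local} below says that $N$ particles placed on a site $j$ at
distance $\mu$ from $B$ leak out at the rate
\[
N^{1 - 2\mu} \, U^{-2\mu} \sum_{b \in B} (\gamma_b^- - \gamma_b^+) \, |(h^\mu)_{bj}|^2 .
\]
This explains the exponent. Such a power law is predicted for classical chains in
\cite[Section 2]{HM}. The content of the theorems is that no other configuration, however
resonant, is slower by a power of $N$.

Our constants depend on the graph, so the results say nothing about the limit
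$L \to \infty$. We also do not know whether (\ref{eq:path}) can be weakened to the control
condition C1 of \cite{CEHR}.

\subsection{Special cases} \label{subsect:special}

In a chain with reservoirs at the ends, (\ref{eq:path}) holds with $b$ an end nearest to $F$.

\begin{corollary}
Let $\Lambda$ be a chain with $L \geq 3$ sites and reservoirs at both ends. Then Theorems
\ref{thm:erg}--\ref{thm:opt} hold with $\ell = \lfloor (L-1)/2 \rfloor$. With a reservoir at
one end only they hold with $\ell = L-1$.
\end{corollary}

Next let $\Lambda$ be a box in $\Z^d$, and let $B$ be a union of faces. Take a point of $F$
nearest to $B$, and let $b$ be its projection on a nearest face in $B$. No point of $F$ is
closer to this face, so a path of length $\dist(B,F)$ from $b$ to $F$ must be perpendicular to
it. This gives (\ref{eq:path}).

\begin{corollary}
Theorems \ref{thm:erg}--\ref{thm:opt} hold for a box in any dimension, if
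$B \neq \Lambda$ is a nonempty union of faces.
\end{corollary}

Since $h$ is arbitrary, disorder and magnetic fields are included. Theorems \ref{thm:rate} and
\ref{thm:opt} also give information when the reservoirs are equal and $\varrho_\infty$ is
explicit. For $U = 0$ the expectations of the $a_i^* a_j$ solve a finite linear system with
constant coefficients, and relax exponentially. Thus the slow relaxation is caused by the
interaction, however weak it is.

\section{The Foster--Lyapunov method} \label{sect:FL}

\subsection{Drift conditions}

All operator identities and inequalities below are meant on finite linear combinations of the
vectors $|m\rangle$. The letters $c, C$ denote positive constants which may change from line to
line, and $|\cdot|$ is the Euclidean norm.

The operator $G$ preserves each $\cH_k$, and $e^{tG}$ is a contraction semigroup. A record
$\zeta$ on $[0,t]$ consists of times $t_1 < \dots < t_p$ and jump operators $J_1, \dots, J_p$,
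where $p \geq 0$. The minimal solution of (\ref{eq:lindblad}), see Davies \cite{D}, is
\begin{equation} \label{eq:dyson}
\cT_t X = \int M_\zeta X M_\zeta^* \, \d \zeta, \qquad
M_\zeta = e^{(t - t_p) G} J_p \cdots e^{(t_2 - t_1) G} J_1 e^{t_1 G} .
\end{equation}
Here $\d \zeta$ sums over $p$ and the $J_i$, and integrates over the times. The formula applies
to $X$ supported on finitely many $\cH_k$, and $\cT_t$ extends to a contraction of the trace
class.

Let $\mathsf{X}$ be the disjoint union of the projective spaces of the $\cH_k$, whose points we
represent by unit vectors. The quantum jump process $(\psi_t)_{t \geq 0}$ on $\mathsf{X}$
follows the normalized flow of $e^{tG}$, and jumps from $\psi$ to $J\psi/\|J\psi\|$ at the rate
$\|J \psi\|^2$; see \cite{BP}. On $\cH_k$ the total rate is at most $C(k+1)$, and a jump changes
$k$ by one, so there is no explosion. Started from $\psi$, the record of the process has the law
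$\| M_\zeta \psi \|^2 \d \zeta$. Hence $\cT_t$ preserves the trace, and
\begin{equation} \label{eq:unravel}
\cT_t ( |\psi\rangle\langle\psi| ) = \E_\psi |\psi_t\rangle\langle\psi_t|, \qquad
\psi \in \mathsf{X}.
\end{equation}

Let $V$ be a symmetric operator which commutes with $\cN$, and put
$v(\psi) = \langle \psi, V \psi \rangle$. The flow changes $v$ at the rate
$\langle \psi, (G^* V + V G) \psi \rangle + v \sum_J \|J\psi\|^2$, and the jumps contribute
$\sum_J \langle J\psi, V J \psi \rangle - v \sum_J \|J \psi\|^2$. Stopping when $k$ becomes
large, we see that $v$ is in the domain of the extended generator $\mathcal{A}$ of the process,
and
\begin{equation} \label{eq:extgen}
\mathcal{A} v (\psi) = \langle \psi, (\cL V) \psi \rangle .
\end{equation}

We use the following result from \cite{DFG} (Propositions 3.6, 3.9 and Theorems 3.10, 3.11 in
the numbering of the arXiv version). Consider a c\`adl\`ag strong Markov process on a locally
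compact separable metric space, with an irreducible skeleton chain. Assume that
\begin{equation} \label{eq:CD}
\mathcal{A} v \leq - \varphi(v) + C \mathbf{1}_{\mathsf{C}},
\end{equation}
where $v \geq 1$ is continuous, $\mathsf{C}$ is a closed petite set on which $v$ is bounded,
and $\varphi$ is positive, increasing, concave and differentiable, with $\varphi' \to 0$ at
infinity. Then there is an invariant probability measure $\pi$ with
$\int \varphi(v) \d \pi < \infty$, and
\begin{equation} \label{eq:DFG}
r_*(t) \, \| \p_\psi \{ \psi_t \in \cdot \} - \pi \|_{\mathrm{TV}} \leq C v(\psi), \qquad
\E_\psi \int_0^\tau r_*(s) \, \d s \leq C v(\psi).
\end{equation}
Here $\tau$ is the hitting time of any fixed closed accessible set, and
$r_* = \varphi \circ H_\varphi^{-1}$ with $H_\varphi(x) = \int_1^x \d s / \varphi(s)$.

Our drift condition is the following operator inequality.

\begin{proposition} \label{prop:drift}
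Let $\delta \in (0, 1/10]$, $\beta = 1 - \delta$, and
$\eta = \delta (2L+2)^{-1} (4L+5)^{-L}$. There are a function $\Psi \geq 1$ on $\N_0^\Lambda$
and a symmetric operator $V$ commuting with $\cN$, such that
$\Psi(n) \leq V \leq 4 \Psi(n)$,
\begin{equation} \label{eq:Psi}
|m|^\beta \leq \log \Psi(m) \leq |m|^\beta \left( 1 + C |m|^{-3 \eta (2L+2)} \right)
\quad \text{for all large } |m|,
\end{equation}
and
\begin{equation} \label{eq:drift}
\cL V \leq - c \, k^{1 - 2\ell - 2\delta} \, V \quad \text{on } \cH_k, \text{ for all large } k.
\end{equation}
\end{proposition}

\subsection{Petite sets}

The vacuum $|0\rangle$ is a point of $\mathsf{X}$, and it can be reached from everywhere.

\begin{proposition} \label{prop:petite}
For every $k$ we have
$\inf \{ \p_\psi \{ \psi_1 = |0\rangle \} : \psi \in \cH_k, \|\psi\| = 1 \} > 0$.
Hence the skeleton chain $(\psi_p)_{p \in \N}$ is irreducible, the vacuum is accessible, and all
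compact subsets of $\mathsf{X}$ are petite.
\end{proposition}

\section{Proofs} \label{sect:proofs}

We may assume that $U = 1$. Indeed, a change of the time unit gives $|U| = 1$, and complex
conjugation in the basis $|m\rangle$ replaces $(U,h)$ by $(-U, -\bar h)$.

\subsection{The generator at large occupation numbers}

Fix $\eta > 0$ and a smooth function $\theta : \R \to \R$. Let $N$ be large and $\eps = 1/N$.
We consider parameters $\alpha, r, \lambda$ with
\begin{equation} \label{eq:param}
\alpha \leq N^{-\eta}, \qquad r = \alpha^{2L+2} \geq N^{-1/10}, \qquad
\eps / r \leq \lambda \leq r .
\end{equation}
Let $K$ be a large integer, to be chosen below. A unit vector
$\omega \in [0,1]^\Lambda$ is called \textit{$\alpha$-admissible} if for every
$q \in \Z^\Lambda$ with $\sum_j |q_j| \leq K$
\[
q \cdot \omega = 0 \quad \text{or} \quad |q \cdot \omega| \geq \alpha .
\]
For such $\omega$ put
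\[
F = \{ j : \omega_j > 0 \}, \quad \mu = \dist(B,F), \quad I = \omega \cdot n, \quad
E = \exp \{ N \lambda \, \theta(\eps I) / 2 \} .
\]
Note that $\omega_j \geq \alpha$ on $F$, and $\mu \leq \ell \leq L - 1$. Let $Q$ be the
projection on the \textit{box} $\{ m : |\eps m - \omega|_\infty \leq r \}$, and $Q'$ the
projection on the \textit{layer} $\{ m : r/2 \leq |\eps m - \omega|_\infty \leq 2r \}$.
Constants do not depend on $N, \alpha, \lambda, \omega$.

\begin{proposition} \label{prop:local}
There is a $K$ such that the following holds for all large $N$, all parameters as in
(\ref{eq:param}), and all $\alpha$-admissible $\omega$. There is a symmetric operator $W$
commuting with $\cN$, such that $\| Q (W - 1) Q \| \leq C \alpha$ and
\[
\cL ( Q E W E Q ) = N \lambda \, E Q \left( - \theta'(1) P + R \right) Q E + R' ,
\]
where $P, R, R'$ are symmetric, and
\[
Q P Q \geq c \, \eps^{2\mu} \alpha^2 Q, \qquad \| Q R Q \| \leq C \eps^{2\mu} \alpha^3, \qquad
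\pm R' \leq C N^2 E^2 Q' .
\]
\end{proposition}

For the proof we introduce classes of operators. Put
\[
z_j = \sqrt{\eps} \, a_j, \qquad y_j = (\eps n_j - \omega_j)/r, \qquad
s_j = \begin{cases} z_j, & j \in F, \\ z_j / \sqrt{r}, & j \notin F . \end{cases}
\]
A \textit{term of size $w$} is an operator $f(y) s$, where $s$ is a word of bounded length in
the $s_j, s_j^*$, and $f$ is a smooth function on $\R^\Lambda$, each derivative of which,
including $f$ itself, is $O(w)$ on each compact set. Let $S(w)$ be the class of sums of
boundedly many such terms, and let $M(w) = E S(w) E$. A term maps $|m\rangle$ to a multiple of
$|m + q\rangle$, for a fixed vector $q$ which we call its \textit{charge}.

The arguments below consist of a number of algebraic operations which is bounded in terms of
$L$ and $\eta$. So the lengths of all the words that occur are bounded in terms of $L$ and
$\eta$, and we take $K$ to be such a bound. We use four rules.

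\smallskip
(a) The classes are closed under adjoints, $S(w) S(w') \subset S(w w')$, and
$[S(w), S(w')] \subset S(w w' \eps / r)$. This follows from $[s_j, s_j^*] \in \{\eps, \eps/r\}$
and $s_j f(y) = f(y + \eps r^{-1} e_j) s_j$, where $e_j$ is the $j$th unit vector.

\smallskip
(b) If $Z \in S(w)$, then $\langle m' | Z | m \rangle$ vanishes for $|m - m'|_1 > K$, and is
$O(w)$ for $|\eps m - \omega|_\infty \leq 2r$. In particular $\| Q Z Q \| \leq C w$.

\smallskip
(c) The derivation $D = \i [I, \cdot \,]$ multiplies a term of charge $q$ by
$\i \, q \cdot \omega$. Let $\Pi$ be the projection which keeps the terms with
$q \cdot \omega = 0$. Both maps preserve $S(w)$. By admissibility, on the operators with
$\Pi Z = 0$ the map $D$ has an inverse, which takes $S(w)$ into $S(w/\alpha)$. The same holds
for $M(w)$, because $E$ commutes with $I$. Multiplication by an operator which commutes with
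$I$ commutes with $\Pi$.

\smallskip
(d) For $Z \in S(w)$,
\begin{equation} \label{eq:conj}
E^{\pm 1} Z E^{\mp 1} \in Z \pm \tfrac12 \lambda \theta'(1) [I, Z] + S(\lambda r w).
\end{equation}
Indeed, for a term with $\nu = q \cdot \omega$ we have
$E Z E^{-1} = Z \exp \{ N \lambda ( \theta(\eps I + \eps \nu) - \theta(\eps I) )/2 \}$. Since
$\eps I = 1 + r \, \omega \cdot y$, the exponent lies in
$\lambda \nu \theta'(1)/2 + S(\lambda r)$. As $\eps / r \leq \lambda$, it follows that
multiplication by $S(w')$ on either side takes $M(w)$ into $M(w w')$, and that
$[S(w'), M(w)] \subset M(\lambda w w')$.

\smallskip

All expansions are carried out to the order $\eps^{2L+2}$. Since $H \in S(N^2)$, the resulting
remainders lie in $S(\eps^{2L})$ or $M(\eps^{2L})$. We call them \textit{negligible}; they are
absorbed by the error terms which we display. Each step of an iteration will gain a factor
$r/\alpha^{} \leq N^{-\eta}$, so a bounded number of steps suffices.

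\begin{lemma} \label{lemma:nf}
There are linear maps $\Phi, \Phi'$ on the classes $S$ and $M$, which commute with taking
adjoints and have the following properties.
\begin{enumerate}
\item[(i)] Up to relative errors $\eps^{2L+2}$ they are inverse to each other, and
multiplicative on products with at most one factor from a class $M$.
\item[(ii)] $\Phi - \mathrm{id}$ and $\Phi' - \mathrm{id}$ map $S(w)$ into $S(rw)$, and $M(w)$
into $M(w \lambda/\alpha)$.
\item[(iii)] $\Phi(\eps H) \in \bar H + S(\eps^{2L+2})$, where $\bar H$ is symmetric and
commutes with $I$, and $Y = \i [\bar H, \cdot \,] - D$ maps $S(w)$ into $S(r w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a symmetric $\chi \in S(1/\alpha)$ the derivation $\partial_\chi = \i [\chi, \cdot \,]$ maps
$S(w)$ into $S(w \eps/(\alpha r)) \subset S(r w)$, and $M(w)$ into $M(w \lambda / \alpha)$. Let
$\Phi_\chi = \sum_{p \leq p_0} \partial_\chi^p / p!$, with $\eta p_0 \geq 2L+2$. By the Leibniz
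rule the pair $\Phi_\chi, \Phi_{-\chi}$ satisfies (i) and (ii). We take for $\Phi$ a composition
of boundedly many maps $\Phi_\chi$, and for $\Phi'$ the composition of the $\Phi_{-\chi}$ in the
reverse order.

Substituting $\eps n = \omega + r y$ we obtain $\eps H \in H_0 + S(1)$, where
\[
H_0 = I + \tfrac12 N r^2 |y|^2 - \tfrac12 N .
\]
By (a), $\i [H_0, \cdot \,] - D$ maps $S(w)$ into $S(rw)$. Suppose that we have reached
$H_0 + Z + A$, with symmetric $Z = \Pi Z \in S(1)$ and $A \in S(w)$, $w \leq 1$. Choose
$\chi = D^{-1} (1 - \Pi) A \in S(w/\alpha)$. Then
\[
\partial_\chi H_0 \in - (1 - \Pi) A + S(w r/\alpha), \qquad
\partial_\chi (Z + A) \in S(w r / \alpha).
\]
The higher powers of $\partial_\chi$ contribute to $S(rw)$. Hence
\[
\Phi_\chi (H_0 + Z + A) \in H_0 + (Z + \Pi A) + S(w r/\alpha).
\]
After boundedly many steps the remainder is in $S(\eps^{2L+2})$, and we put
$\bar H = H_0 + Z$.
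\end{proof}

Write $\hat z_j = \Phi z_j = \bar z_j + u_j$, where $\bar z_j = \Pi \hat z_j$. The next lemma
measures how much of the fast oscillation reaches the reservoirs. Put $\sigma = \eps/\alpha$. For
$b \in B$, and for each value $\nu$ taken by $\omega$ on $F$, put
\[
\xi_{b,\nu} = \eps^\mu \nu^{-\mu} \sum_{i : \, \omega_i = \nu} (h^\mu)_{bi} \, z_i
\in S(\sigma^\mu).
\]

\begin{lemma} \label{lemma:u}
For every $b \in B$ we have $u_b \in \sum_\nu \xi_{b,\nu} + S(\sigma^\mu r / \alpha)$.
\end{lemma}

\begin{proof}
Let $d_j = \dist(j,F)$. We apply $\Phi$ to the equation of motion
\[
\i [\eps H, z_j] = - \i \, z_j^* z_j z_j - \i \eps \sum_i h_{ji} z_i ,
\]
and then we apply $1 - \Pi$. Up to negligible terms this gives
\[
(D + Y) u_j = - \i (1 - \Pi) \left( \hat z_j^* \hat z_j \hat z_j - \bar z_j^* \bar z_j \bar z_j
\right) - \i \eps \sum_i h_{ji} u_i .
\]
For $j \notin F$ the operators $\hat z_j$ and $\bar z_j$ lie in $S(\sqrt r)$. The difference of
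the two cubes is a sum of three products, each of which has one factor $u_j$ or $u_j^*$ and two
factors in $S(\sqrt r)$. Therefore, for $j \notin F$ and $w \geq \sigma^{L-1}$,
\begin{equation} \label{eq:rec}
u_j \in S(w) \quad \Longrightarrow \quad
D u_j \in - \i \eps \sum_i h_{ji} u_i + S(r w) .
\end{equation}

We first show by induction on $p$ that $u_j \in S(\sigma^p)$ whenever $d_j \geq p$. This is
clear for $p = 0$. If $d_j \geq p+1$, then all the $u_i$ occurring in (\ref{eq:rec}) are in
$S(\sigma^p)$. So $u_j \in S(w)$ implies $u_j \in S(\sigma^{p+1} + w r/\alpha)$. Boundedly many
repetitions give $u_j \in S(\sigma^{p+1})$.

Next we show that if $d_j = p$, then
\begin{equation} \label{eq:lead}
u_j \in \eps^p \sum_{i \in F} \omega_i^{-p} (h^p)_{ji} \, z_i + S(\sigma^p r / \alpha).
\end{equation}
For $p = 0$ this follows from Lemma \ref{lemma:nf} (ii) and $\Pi z_j = 0$. For $p \geq 1$ we
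use (\ref{eq:rec}) with $w = \sigma^p$. The indices $i$ with $d_i \geq p$ contribute to
$S(\eps \sigma^p)$, and for those with $d_i = p-1$ we insert (\ref{eq:lead}). Since
$D z_i = - \i \omega_i z_i$, inverting $D$ gives (\ref{eq:lead}) for $j$. Here we used that
$(h^{p-1})_{ii'} = 0$ if $i' \in F$ and $d_i \geq p$.

This proves the lemma if $d_b = \mu$. If $d_b > \mu$, then $\xi_{b,\nu} = 0$ and
$u_b \in S(\sigma^{\mu+1}) \subset S(\sigma^\mu r/\alpha)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
By (\ref{eq:gen}) and Lemma \ref{lemma:nf}, on $M(1)$ we have $\cL \Phi' = \Phi' \hat \cL$ up to
negligible terms, where
\[
\hat \cL = N \Big( D + Y + \sum_{b}
( \gamma_b^- \cD_{\hat z_b} + \gamma_b^+ \cD_{\hat z_b^*} ) \Big)
= N ( D + \cR + \cR' ).
\]
In the last expression
$\cR = Y + \sum_b ( \gamma_b^- \cD_{\bar z_b} + \gamma_b^+ \cD_{\bar z_b^*} )$, and $\cR'$
collects the terms with at least one factor $u_b$ or $u_b^*$. Since $\bar H$ and $\bar z_b$
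commute with $I$, and hence with $E$, the map $\cR$ commutes with $\Pi$, and
$(D + \cR) E^2 = 0$. By (d), Lemma \ref{lemma:u} and $\lambda \leq r$,
\begin{equation} \label{eq:RR}
\cR M(w) \subset M(r w), \qquad \cR' M(w) \subset M(\lambda \sigma^\mu w).
\end{equation}

\smallskip
\textit{The averaged drift.} The projection $\Pi$ annihilates the terms of $\cR' E^2$ which
have exactly one factor $u_b$ or $u_b^*$. Thus
\[
\Pi \cR' E^2 = \sum_b \Pi ( \gamma_b^- \cD_{u_b} + \gamma_b^+ \cD_{u_b^*} ) E^2 .
\]
For $z \in S(\sigma^\mu)$, formula (\ref{eq:conj}) gives
\[
E^{-1} ( \cD_z E^2 ) E^{-1} \in
\tfrac12 \lambda \theta'(1) \left( z^* [I, z] - [I, z^*] z \right) + S(\lambda r \sigma^{2\mu}).
\]
We insert Lemma \ref{lemma:u}, and use $[I, \xi_{b,\nu}] = - \nu \xi_{b,\nu}$. The projection
$\Pi$ removes the products with different values of $\nu$. Up to $S(\sigma^{2\mu} r/\alpha)$, the
bracket becomes $- 2 \sum_\nu \nu \, \xi_{b,\nu}^* \xi_{b,\nu}$ for $z = u_b$, and
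$2 \sum_\nu \nu \, \xi_{b,\nu} \xi_{b,\nu}^*$ for $z = u_b^*$. As
$[\xi_{b,\nu}, \xi_{b,\nu}^*] \in S(\eps \sigma^{2\mu})$, we arrive at
\begin{equation} \label{eq:avg}
\begin{gathered}
\Pi \cR' E^2 \in - \lambda \theta'(1) E P E + M(\lambda \sigma^{2\mu} r / \alpha), \\
P = \sum_{b \in B} (\gamma_b^- - \gamma_b^+) \sum_\nu \nu \, \xi_{b,\nu}^* \xi_{b,\nu}
\in S(\sigma^{2\mu}).
\end{gathered}
\end{equation}
Every summand of $P$ is nonnegative. For the site $b$ given by (\ref{eq:path}) there is exactly
one $i \in F$ with $(h^\mu)_{bi} \neq 0$, and this entry is a product of $\mu$ hopping
amplitudes. Hence $P \geq c \, \eps^{2\mu} \omega_i^{1 - 2\mu} \, \eps n_i$. We have
$\omega_i^{1-2\mu} \geq \alpha$, and $\eps n_i \geq \alpha/2$ on the box. So
$Q P Q \geq c \, \eps^{2\mu} \alpha^2 Q$.

\smallskip
\textit{The oscillating part.} Let $f = (1 - \Pi) \cR' E^2 \in M(\lambda \sigma^\mu)$, and put
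\[
g = - \sum_{p \leq p_0} ( - D^{-1} \cR )^p D^{-1} f \in M(\lambda \sigma^\mu / \alpha).
\]
By (\ref{eq:RR}) each power gains a factor $r/\alpha$, so $(D + \cR) g + f$ is in
$M(\eps^{2L+2})$. Also $\cR' g \in M(\lambda^2 \sigma^{2\mu} / \alpha)$. Therefore
\begin{equation} \label{eq:dressed}
\hat \cL (E^2 + g) \in - N \lambda \theta'(1) E P E + M(N \lambda \sigma^{2\mu} r/\alpha).
\end{equation}
Define $W$ by $E W E = \Phi'(E^2 + g)$. It is symmetric, and $W - 1 \in S(\lambda/\alpha)
\subset S(\alpha)$. By Lemma \ref{lemma:nf} (ii), the map $\Phi'$ changes the right-hand side of
(\ref{eq:dressed}) only within its error class. Thus
\[
\cL (E W E) = N \lambda E ( - \theta'(1) P + R ) E, \qquad
R \in S(\sigma^{2\mu} r/\alpha) \subset S(\eps^{2\mu} \alpha^3),
\]
where the inclusion uses $r = \alpha^{2L+2}$ and $\mu \leq L-1$. We may discard from $W$ and $R$
the terms with $\sum_j q_j \neq 0$, because this operation commutes with $\cL$ and does not
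change $P$. Then $W$ commutes with $\cN$.

\smallskip
\textit{The cutoff.} Put $R' = \cL(Q E W E Q) - Q \cL(E W E) Q$. The entry $(m,m')$ of $\cL X$
depends only on the entries of $X$ at nearby pairs of indices, with coefficients $O(N^2)$ when
$m, m'$ are of order $N$. By (b), the entry $(m,m')$ of $R'$ vanishes unless $|m - m'|$ is
bounded and $|m - N \omega|_\infty$ is within a bounded distance of $Nr$. In that case $m$ and
$m'$ belong to the layer, and the entry of $E^{-1} R' E^{-1}$ is $O(N^2)$. The Schur test gives
$\pm R' \leq C N^2 E^2 Q'$.
\end{proof}

\subsection{Drift conditions}

Let $\delta, \beta, \eta$ be as in Proposition \ref{prop:drift}, and put
\[
\alpha_s = N^{- \eta (4L+5)^s}, \qquad r_s = \alpha_s^{2L+2}, \qquad s = 0, \dots, L+1 .
\]
Then $\alpha_{s+1} = \alpha_s r_s^2$, and $r_s \geq N^{-\delta}$ for $s \leq L$. Every direction
is very close to an admissible one.

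\begin{lemma} \label{lemma:cover}
Let $N$ be large. For every unit vector $x \in [0,1]^\Lambda$ there are $s \leq L$ and an
$\alpha_s$-admissible $\omega$ with $|x - \omega| \leq r_s^2$.
\end{lemma}

\begin{proof}
Let $\Gamma_s$ be the span of the $q \in \Z^\Lambda$ with $|q|_1 \leq K$ and
$|q \cdot x| \leq 2 \alpha_s$. These $L+2$ subspaces decrease, so $\Gamma_s = \Gamma_{s+1}$ for
some $s \leq L$. This space has a basis, from a fixed finite list, whose members satisfy
$|q \cdot x| \leq 2 \alpha_{s+1}$. Hence the normalized projection $\omega$ of $x$ on
$\Gamma_s^\perp$ satisfies $|x - \omega| \leq C \alpha_s r_s^2$. Let $|q|_1 \leq K$. If
$q \in \Gamma_s$, then $q \cdot \omega = 0$. Otherwise
$|q \cdot \omega| \geq 2 \alpha_s - C \alpha_s r_s^2 \geq \alpha_s$. Taking $q = e_j$ and using
$x_j \geq 0$ we also see that $\omega_j \geq 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:drift}]
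Let $\theta(t) = t^\beta - (t-1)^2$ for $t \geq 1/2$, extended smoothly to $\R$. For each integer
$N \geq N_0$, with $N_0$ large, and each $s \leq L$, choose a maximal $r_s^2$-separated set of
$\alpha_s$-admissible vectors. It has at most $C N^L$ elements. A \textit{label} is a triple
$\iota = (N, s, \omega)$ with $\omega$ in this set. For each label we apply Proposition
\ref{prop:local} with $\alpha = \alpha_s$, $r = r_s$ and $\lambda = N^{-\delta}$, so that
$N \lambda = N^\beta$. Put
\[
V_\iota = e^{N^\beta r^3} Q E W E Q, \qquad
\Psi_\iota(m) = \exp \{ N^\beta ( \theta(\eps \, \omega \cdot m) + r^3 ) \} .
\]
The factor $e^{N^\beta r^3}$ favors the labels with wide boxes, which is what makes the
different values of $s$ fit together. We have
$\frac12 \Psi_\iota(n) Q \leq V_\iota \leq 2 \Psi_\iota(n) Q$. Since $\theta'(1) = \beta > 0$,
$\mu \leq \ell$ and $\alpha^2 \geq N^{-\delta}$,
\begin{equation} \label{eq:label}
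\cL V_\iota \leq - c N^{1 - 2\ell - 2\delta} \, \Psi_\iota(n) Q + C N^2 \Psi_\iota(n) Q' .
\end{equation}

Let $m$ be in the box or the layer of $\iota$, and write $\eps m = t \omega + x^\perp$, with
$x^\perp$ orthogonal to $\omega$. As $t$ is close to one and $x^\perp$ is small,
$|\eps m|^\beta - t^\beta$ is comparable to $|x^\perp|^2$. Also
$|\eps m - \omega|^2 = (t-1)^2 + |x^\perp|^2$. Hence
\begin{equation} \label{eq:quad}
N^\beta ( r^3 - C |\eps m - \omega|^2 ) \leq \log \Psi_\iota(m) - |m|^\beta \leq
N^\beta ( r^3 - c |\eps m - \omega|^2 ) .
\end{equation}
For a given $m$ such labels have $|m|/2 \leq N \leq 2|m|$, and there are at most $C |m|^{L+1}$
of them. We draw two conclusions for large $|m|$.

First, if $m$ is in the layer of $\iota$, then $|\eps m - \omega| \geq r/2$. Since
$N^\beta r^2 \geq N^{7/10}$, we get
\begin{equation} \label{eq:bad}
\log \Psi_\iota(m) \leq |m|^\beta - |m|^{1/2} .
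\end{equation}
Second, take $N = \lfloor |m| \rfloor$ and apply Lemma \ref{lemma:cover} to $m/|m|$. We find a
label with $|\eps m - \omega| \leq 3 r^2$. Its box contains $m$, and by (\ref{eq:quad})
\begin{equation} \label{eq:good}
\log \Psi_\iota(m) \geq |m|^\beta .
\end{equation}

Now define
\[
V = 2 + 2 \sum_\iota V_\iota, \qquad \Psi(m) = 1 + \sum_\iota \Psi_\iota(m),
\]
where the second sum is over the labels whose box contains $m$. Then
$\Psi(n) \leq V \leq 4 \Psi(n)$. The bounds (\ref{eq:Psi}) follow from (\ref{eq:good}),
(\ref{eq:quad}) and $r \leq r_0 = N^{-\eta(2L+2)}$. Summing (\ref{eq:label}) and using
(\ref{eq:bad}), we bound $\cL V$ from above by a diagonal operator whose entry at a large $m$ is
at most
\[
- c |m|^{1 - 2\ell - 2\delta} (\Psi(m) - 1) + C |m|^{L+3} \exp \{ |m|^\beta - |m|^{1/2} \} .
\]
By (\ref{eq:good}) the first term dominates. On $\cH_k$ we have $k/\sqrt L \leq |m| \leq k$, and
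(\ref{eq:drift}) follows.
\end{proof}

\subsection{Petite sets}

\begin{proof}[Proof of Proposition \ref{prop:petite}]
Let $k \geq 1$ and $t > 0$. Starting from $\psi \in \cH_k$, the probability that the first jump
occurs before $t$ and is a loss equals
\begin{equation} \label{eq:loss}
\sum_{b \in B} \gamma_b^- \int_0^t \| a_b e^{sG} \psi \|^2 \, \d s .
\end{equation}
The vectors of $\cH_k$ for which (\ref{eq:loss}) vanishes form a $G$-invariant subspace
$\mathcal{K}$, which is annihilated by the $a_b$, $b \in B$. Let
$F = \{ i : a_i \mathcal{K} \neq 0 \}$, and suppose that $F$ is nonempty. The path given by
(\ref{eq:path}) has positive length. Let $j, i$ be its last two sites. Then $j \notin F$, and
$i$ is the only neighbor of $j$ in $F$. For $\psi \in \mathcal{K}$ we obtain
\[
0 = [a_j, G] \psi = - \i \, h_{ji} \, a_i \psi ,
\]
which contradicts $i \in F$. So every $a_i$ annihilates $\mathcal{K}$, and $\mathcal{K} = 0$.

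By compactness, (\ref{eq:loss}) is bounded away from zero on the unit sphere of $\cH_k$. Thus,
with a probability bounded from below, the first $k$ jumps are losses, each waiting time is less
than $1/k$, and the process then stays in the vacuum until time $1$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorems \ref{thm:erg} and \ref{thm:rate}]
Take $V$ from Proposition \ref{prop:drift}, and let $v(\psi) = \langle \psi, V \psi \rangle$. By
(\ref{eq:Psi}), for $\psi \in \cH_k$ and large $k$,
\begin{equation} \label{eq:vk}
c k^\beta \leq \log v(\psi) \leq 2 k^\beta .
\end{equation}
By (\ref{eq:extgen}) and (\ref{eq:drift}), condition (\ref{eq:CD}) holds with a compact set
$\mathsf{C}$ and
\[
\varphi(x) = c \, x \, (p + 2 + \log x)^{-p}, \qquad p = (2 \ell - 1 + 2 \delta)/\beta .
\]
This function is increasing and concave on $[1,\infty)$. Integration gives
$r_*(t) \geq c \exp \{ c t^{\kappa'} \}$, where
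\[
\kappa' = \frac{1}{p+1} = \frac{1 - \delta}{2 \ell + \delta} .
\]
Given $\kappa < 1/(2\ell)$, we take $\delta$ so small that $\kappa' > \kappa$. By Proposition
\ref{prop:petite} the result quoted from \cite{DFG} applies. Put
$\varrho_\infty = \int |\psi\rangle\langle\psi| \, \pi(\d \psi)$. By (\ref{eq:unravel}) it is a
steady state, and it commutes with $\cN$. If $\tau$ is the hitting time of the vacuum, then
(\ref{eq:DFG}) yields, for $\psi \in \mathsf{X}$,
\begin{equation} \label{eq:diag}
\| \cT_t (|\psi\rangle\langle\psi|) - \varrho_\infty \|_1 + \p_\psi \{ \tau > t \}
\leq C v(\psi) \, e^{- 2 t^{\kappa}} .
\end{equation}

It remains to treat coherences between different particle numbers. Let $\phi_k \in \cH_k$ and
$\phi_{k'} \in \cH_{k'}$ be unit vectors, with $k' < k$. If a record $\zeta$ takes $\phi_k$ to
the vacuum at some time up to $t$, then at that time it contains $k$ more losses than gains. So
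$M_\zeta \phi_{k'} = 0$. By (\ref{eq:dyson}) and the Cauchy--Schwarz inequality,
\begin{equation} \label{eq:offdiag}
\| \cT_t ( |\phi_k\rangle\langle\phi_{k'}| ) \|_1
\leq \int \| M_\zeta \phi_k \| \, \| M_\zeta \phi_{k'} \| \, \d \zeta
\leq \p_{\phi_k} \{ \tau > t \}^{1/2} .
\end{equation}
Let $\phi = \sum_k c_k \phi_k$ be a unit vector, first with finitely many terms, and put
$v_k = v(\phi_k)$. Since $\sum_{k' < k} |c_{k'}| \leq \sqrt k$, from (\ref{eq:diag}) and
(\ref{eq:offdiag}) we get
\[
\begin{split}
\| \cT_t (|\phi\rangle\langle\phi|) - \varrho_\infty \|_1
& \leq C e^{-t^\kappa} \sum_k \left( |c_k|^2 v_k + |c_k| \sqrt{k v_k} \right) \\
& \leq C e^{-t^\kappa} \sum_k |c_k|^2 (1 + k)^3 v_k .
\end{split}
\]
The last step uses the Cauchy--Schwarz inequality and $v_k \geq 1$. By (\ref{eq:vk}), the last
sum is at most $C \langle \phi, e^{\cN^{\beta'}} \phi \rangle$ for any $\beta' \in (\beta, 1)$.
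The bound passes to all $\phi$ by truncation, and to mixed states by convexity. This proves
Theorem \ref{thm:rate}.

States with boundedly many particles are dense, and $\cT_t$ is a contraction. So
$\cT_t \varrho \to \varrho_\infty$ for every state $\varrho$. In particular the steady state is
unique, and it does not depend on $\delta$. The moment bound follows from
$\int \varphi(v) \d \pi < \infty$ and (\ref{eq:vk}), because $\delta$ is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
Theorem \ref{thm:rate} gives $t_{\mathrm{mix}}(N) \leq C N^{1/\kappa}$ for every
$\kappa < 1/(2\ell)$. In the same way, the last assertion of the theorem follows from the lower
bound on $t_{\mathrm{mix}}$, which we now prove.

Fix $\delta$, and let $\beta, \eta, \Psi, V$ be as in Proposition \ref{prop:drift}. Choose $j$
with $\dist(j,B) = \ell$, and put $\varrho_t = \cT_t ( |N e_j\rangle\langle N e_j| )$. We apply
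Proposition \ref{prop:local} with
\[
\omega = e_j, \quad \alpha = N^{-\eta}, \quad r = \alpha^{2L+2}, \quad
\lambda = \eps r^{-5}, \quad \theta(t) = -(t-1)^2 .
\]
Then (\ref{eq:param}) holds, $\mu = \ell$, $\theta'(1) = 0$, and
$E^2 = \exp \{ - r^{-5} (\eps n_j - 1)^2 \} \leq 1$. The finite rank operator $Z = Q E W E Q$
satisfies $0 \leq Z \leq (1 + o(1)) Q$, $\Tr (\varrho_0 Z) = 1 + o(1)$, and
\begin{equation} \label{eq:LZ}
\cL Z \geq - C r^{-5} \alpha^3 N^{-2\ell} - C N^2 E^2 Q' .
\end{equation}

We claim that $\Tr (\varrho_t E^2 Q')$ is smaller than any power of $1/N$, uniformly in
$t \leq N^{2\ell}$. Let $m$ be in the layer. If $|\eps m_j - 1| \geq r^{9/4}$, then the entry of
$E^2$ at $m$ is at most $\exp \{ - r^{-1/2} \}$. Otherwise $\eps m_i \geq r/2$ for some
$i \neq j$, and so $|m|^\beta \geq N^\beta (1 + c r^2)$. Now $\mathcal{A} v$ is bounded from
above, so (\ref{eq:unravel}) and (\ref{eq:Psi}) give
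\[
\Tr ( \varrho_t \Psi(n) ) \leq \E \, v(\psi_t) \leq 4 \exp \{ N^\beta (1 + C r^3) \} + C t .
\]
By Markov's inequality and the lower bound in (\ref{eq:Psi}), the points $m$ of the second kind
have total weight at most $C \exp \{ - c N^\beta r^2 \}$ in the state $\varrho_t$. This proves
the claim.

Let $t \leq N^{2\ell - 5\delta}$. Dynkin's formula, (\ref{eq:LZ}) and $r \geq N^{-\delta}$ give
$\Tr (\varrho_t Z) \geq 1 - o(1)$. On the other hand
$\Tr (\varrho_\infty Z) \leq 2 \Tr (\varrho_\infty Q) \to 0$. Hence
$\| \varrho_t - \varrho_\infty \|_1 \geq 1 - o(1)$, and
$t_{\mathrm{mix}}(N) \geq N^{2\ell - 5\delta}$ for large $N$. As $\delta$ is arbitrarily small,
the theorem follows.
\end{proof}

\end{document}
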